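\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HLTL}{\text{HyperLTL}}
\newcommand{\SHLTL}{\text{HyperLTL$_{S}$}}
\newcommand{\AP}{\textsf{AP}}
\newcommand{\Au}{\mathcal{A}}
\newcommand{\Bu}{\mathcal{B}}
\newcommand{\Ku}{\mathcal{K}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\Hist}{\mathcal{H}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\key}{\textit{key}}
\newcommand{\ann}{\textit{ann}}
\newcommand{\depth}{\textit{dp}}
\newcommand{\eq}{\textit{eq}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NL}{\textsc{Nlogspace}}

\begin{document}

\title{Canonical Forms for Asynchronous Observers}
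\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Logics for asynchronous hyperproperties compare executions in two ways.
Stuttering $\HLTL$ extracts a sequence of observations from each execution separately, whereas asynchronous automata and trajectory quantifiers guess an alignment of the executions.
The second mechanism is more general, and even its simplest verification problems are undecidable.
We prove that the gap disappears for the relations on which information-flow security is built.
Every equivalence relation on finite executions that is accepted by a nondeterministic asynchronous automaton is, effectively, stuttering equivalence for some finite-state labelling.
The core result is that every rational equivalence relation has a regular cross-section, which answers a question raised by Johnson in 1985.
It follows that model checking is decidable for noninterference policies with an arbitrary asynchronous premise and arbitrary finite-state observers in the conclusion.
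Decidability extends to infinite traces for finitely refutable observers and, over finite executions, to any quantifier alternation for linearly ordered observers.
Dropping either symmetry or transitivity brings undecidability back.
\end{abstract}

\section{Introduction}\label{sec:intro}

Model checking decides whether the executions of a finite-state system meet a specification.
Classical temporal logics look at one execution at a time.
Confidentiality, like other \emph{hyperproperties}~\cite{CS10}, constrains several executions jointly, and $\HLTL$~\cite{CFKMRS14} expresses it by quantifying over traces and advancing along all of them in lockstep.
Lockstep does not suit an attacker without a clock, since two executions that look the same may reach corresponding points after very different numbers of steps.

Two remedies have been proposed.
The first is based on \emph{observations}.
In the logic \emph{Stuttering $\HLTL$} ($\SHLTL$) of Bozzelli, Peron and S\'anchez~\cite{BPS21}, each trace is stripped of the positions at which nothing relevant changes, and the resulting sequences are compared.
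With a single notion of relevance (\emph{simple $\SHLTL$}), model checking is decidable.
The second remedy is based on \emph{alignments}.
Asynchronous word automata~\cite{GMO21} and the trajectories of Asynchronous $\HLTL$~\cite{BCBFS21} guess, step by step, which trace moves next.
This describes many more relations, but it is already undecidable whether a nondeterministic two-tape automaton relates all pairs of finite words~\cite{FR68}.

The relation at the heart of a security policy is not arbitrary, however.
It says that somebody cannot tell two executions apart, so it is an equivalence relation.
Are there finite-state notions of indistinguishability that need a guessed alignment, and so escape the observation-based approach?
And can noninterference be verified for \emph{every} finite-state notion of indistinguishability?

\paragraph*{Our contribution}
We call \emph{observer} an equivalence relation on finite executions that is accepted by a nondeterministic asynchronous automaton.
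In the language of automata theory, this is a rational equivalence relation.
Our main result (Theorem~\ref{thm:main}) is that every observer has a computable \emph{regular cross-section}, that is, a regular language with exactly one word in each class.
Equivalently, every rational equivalence relation is the kernel of a rational function.
Johnson asked whether this holds in 1985~\cite{Joh85,Joh86}, and to our knowledge the question has been open since.

We deduce that the observation-based approach is complete.
After a finite-state labelling of each execution, every observer is defined by the simple $\SHLTL$ formula for stuttering equivalence (Theorem~\ref{thm:stutter}).
One can also decide whether an observer needs asynchrony at all, or is already definable in $\HLTL$ (Corollary~\ref{cor:sync}).

We then turn to model checking.
A \emph{flow policy} says that all tuples of executions accepted by an arbitrary nondeterministic asynchronous automaton satisfy a positive Boolean combination of indistinguishability statements, for any number of observers.
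Model checking flow policies is decidable, and is in \NL\ for a fixed policy (Theorem~\ref{thm:policy}).
In particular, inclusion and equality of rational equivalence relations are decidable.
Model checking stays decidable on infinite traces for finitely refutable observers, which include all topologically closed ones as well as stuttering equivalence (Theorem~\ref{thm:omega}).
Over finite executions, it is also decidable for arbitrary quantifier alternation if the observers are ordered by refinement (Theorem~\ref{thm:chain}).
The main theorem itself is about finite executions; its analogue for infinite traces is false.

\paragraph*{Related work}
The asynchronous hyperlogics are compared in~\cite{BPS22}, and their degrees of undecidability are studied in~\cite{RZ26a,RZ26b}.
The decidable fragments in~\cite{BPS21,BCBFS21,GMO21,BBST24} restrict the \emph{form} of the alignment: it is dictated by stuttering, its lag is bounded, or it switches between traces boundedly often.
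We leave the alignment free and assume only that the relation is an equivalence.
For an observer that is already presented by an observation function, noninterference reduces to the classical functionality test for transducers~\cite{GI83}.
Our task is to show that such a function always exists, and to find it.

The closest earlier work is Johnson's~\cite{Joh85,Joh86}.
He obtained regular cross-sections in special cases, among them deterministic automata and one-letter alphabets, and he reduced the general question to relations with finite classes.
He also showed that the obvious candidates fail: neither the shortest nor the lexicographically least representatives need form a regular language.
Fournier and Lhote~\cite{FL19} study when an observer is the kernel of a \emph{sequential} function.

Our proof borrows Johnson's reduction (Lemma~\ref{lem:finite}), the classical annotation of a word by regular look-ahead~\cite{EM65}, and the buffering of bounded lags~\cite{FS93}.
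The new step is an exchange argument with a longest word of a class (Lemma~\ref{lem:exchange}).
It shows that no run can build up a large lag along a common annotated prefix.

\section{Preliminaries}\label{sec:prelim}

We fix a finite set $\AP$ of atomic propositions and put $\Sigma=2^{\AP}$; the results on words hold for any finite alphabet.
A \emph{history} is a finite word over $\Sigma$, and a \emph{trace} is an infinite one.
The empty word is $\eps$.
For a finite Kripke structure $\Ku$, we write $\Hist(\Ku)$ for the regular language of finite prefixes of its traces.
If $F$ is a set of states of $\Ku$, then $\Lang(\Ku,F)$ is the set of traces of the paths that visit $F$ infinitely often.

\subsection{Relativized Stuttering}

We need only one formula of $\SHLTL$~\cite{BPS21}.
For $\Gamma\subseteq\AP$, project a trace onto $\Gamma$ and collapse each maximal block of equal letters to a single letter.
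We call the resulting finite or infinite sequence the \emph{$\Gamma$-view} of the trace.
The simple $\SHLTL$ formula
\[
\eq_\Gamma(x,y)\;=\;\textsf{G}_\Gamma\bigwedge_{p\in\Gamma}\bigl(p[x]\leftrightarrow p[y]\bigr)
\]
holds exactly when the traces bound to $x$ and $y$ have the same $\Gamma$-view.
To evaluate formulas on a history $u$, we use the trace $\widehat{u}=u\,\{\textit{end}\}^\omega$, where $\textit{end}$ is a fresh proposition.

\subsection{Asynchronous Automata}

A \emph{$k$-tape automaton} is a finite automaton with initial and final states in which every transition reads one letter from one of $k$ tapes.
The \emph{label} of a path is the $k$-tuple of words that it reads.
A path is \emph{accepting} if it leads from an initial to a final state, and the automaton accepts the labels of its accepting paths.
The accepted relations are called \emph{rational}.
This is the nondeterministic, finite-word form of the automata of~\cite{GMO21}.
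An automaton is \emph{trim} if every state lies on an accepting path.

Rational relations are effectively closed under union, componentwise concatenation, inverse, composition, and intersection with products of regular languages.
Their projections to one tape are effectively regular, and transitions that read nothing can be eliminated~\cite{Ber79}.
A \emph{rational function} is a binary rational relation that is a partial function.
A relation is \emph{synchronous} if a finite automaton accepts it while reading all tapes in lockstep, with the shorter words padded.

\begin{proposition}[\cite{GI81,GI83}]\label{prop:neq}
Given a $k$-tape automaton and a set $J$ of pairs of tapes, one can decide whether it accepts a tuple $(w_1,\ldots,w_k)$ with $w_i\neq w_j$ for all $(i,j)\in J$.
For fixed $k$ and a fixed alphabet, the problem is in \NL, also if some transitions read nothing.
\end{proposition}

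Indeed, after appending an end marker, two words are distinct iff they carry different letters at some common position.
Two counters with one reversal each can check that the guessed positions agree, and emptiness of such counter automata has the stated complexity.

\subsection{Observers}

\begin{definition}[Observers]
An \emph{observer over $D\subseteq\Sigma^*$} is an equivalence relation $\sim$ on $D$ that is rational.
It is given by a two-tape automaton.
A \emph{cross-section} of $\sim$ is a set $C\subseteq D$ with exactly one word in each class.
\end{definition}

The set $D$ is regular, being a projection of $\sim$.
If $D$ is not mentioned, it is $\Sigma^*$.
An observer over $D$ extends to $\Sigma^*$ by making $\Sigma^*\setminus D$ one more class.
Its restriction to a regular subset of $D$ is again an observer.

\section{Canonical Forms of Observers}\label{sec:canonical}

This section establishes the following result.

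\begin{theorem}\label{thm:main}
Given an observer $\sim$ over $D$, one can construct in elementary time a regular cross-section of $\sim$, and a rational function $f:D\to D$ such that for all $u,v\in D$,
\[
u\sim f(u)\qquad\text{and}\qquad u\sim v\iff f(u)=f(v).
\]
\end{theorem}

If $C$ is a regular cross-section, then $f={\sim}\cap(\Sigma^*\times C)$ has the required properties, so it suffices to construct $C$.
Subsection~\ref{sec:finite} makes the classes finite.
Subsection~\ref{sec:lag} bounds the lag of runs, and Subsection~\ref{sec:select} selects the representatives.
Subsection~\ref{sec:stutter} draws the consequences for $\SHLTL$.

\medskip\noindent\textbf{Examples of Observers.}
Having the same $\Gamma$-view is an observer.
So is having the same $\Gamma$-view once all aborted transactions are erased; here the relevance of a step depends on the future.
For a third example, consider two implementations that spend different numbers of steps on two tasks.
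Let $\sim$ identify $a^{2i}b^{j}c$ with $a^{i}b^{2j}d$ for all $i,j\geq0$, and nothing else.
The word $a^{2i}b^jc$ is a shortest word of its class iff $i\leq j$, so the shortest representatives do not form a regular language.
A regular choice exists, but it has to look ahead at the last letter.
The proof shows that a finite look-ahead of this kind always suffices.

\subsection{Reduction to Finite Classes}\label{sec:finite}

\begin{lemma}[\cite{Joh85}]\label{lem:finite}
Given an observer $\sim$ over $D$, one can construct a regular set $D_0\subseteq D$ whose intersection with each class is finite and non-empty.
\end{lemma}

\begin{proof}
Take an automaton for $\sim$ with $n$ states.
Call $u$ \emph{reducible} if some accepting path that reads $u$ on the first tape contains a cycle with label $(z,\eps)$, where $z\neq\eps$.
The reducible words form a regular language: an automaton for it guesses the path and the cycle.
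Let $D_0$ be the set of words of $D$ that are not reducible.

Let $u$ be reducible, by a path with label $(u,v)$.
Deleting the cycle gives a word $u'$ with $|u'|<|u|$ and $u'\sim v\sim u$.
Hence the shortest words of every class are in $D_0$.

Now fix $v\in D$ and let $u\in D_0$ with $u\sim v$.
On an accepting path with label $(u,v)$, fewer than $n$ consecutive transitions read the first tape.
So $|u|\leq n(|v|+1)$, and there are only finitely many such $u$.
\end{proof}

A cross-section of the restriction of $\sim$ to $D_0$ is a cross-section of $\sim$.
This justifies the following.

\medskip\noindent\textbf{Assumption.}
Until the end of Subsection~\ref{sec:select}, all classes of $\sim$ are finite, and $\Au$ is a trim automaton for $\sim$ with state set $Q$ of size $n\geq1$.

\subsection{Types and Bounded Lag}\label{sec:lag}

No non-empty cycle of $\Au$ reads one tape only, because repeating it would produce an infinite class.
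Hence the label $(u,v)$ of any path of $\Au$ satisfies
\begin{equation}\label{eq:lip}
|u|\leq n(|v|+1)\quad\text{and}\quad |v|\leq n(|u|+1).
\end{equation}

For $q\in Q$, let $R_q$ be the set of labels of the paths from $q$ to a final state.
The \emph{type} of a word $s$ is
\[
\tau(s)=\{q\in Q\mid (s,t)\in R_q\text{ for some word }t\}.
\]
There are at most $2^n$ types, and the words of a given type form a regular language.
A state $q$ is in $\tau(ws)$ iff some path from $q$ to a state of $\tau(s)$ reads $w$ on the first tape.
Therefore, for all words $w,s,s'$,
\begin{equation}\label{eq:cong}
\tau(s)=\tau(s')\ \Longrightarrow\ \tau(ws)=\tau(ws').
\end{equation}

The next lemma is the crucial use of the assumption that $\sim$ is an equivalence.
Its point is that the bound does not depend on $w$.

\begin{lemma}[Exchange]\label{lem:exchange}
If $ws\sim ws'$ and $\tau(s)=\tau(s')$, then $|s'|\leq n\bigl(n(|s|+1)+1\bigr)$.
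\end{lemma}

\begin{proof}
Let $v$ be a longest word in the class of $ws$.
Cut an accepting path with label $(ws,v)$ at a point where it has read exactly $w$ on the first tape.
Let $q$ be the state at this point, and write $v=v_1v_2$, where the first part of the path has label $(w,v_1)$ and $(s,v_2)\in R_q$.

Then $q\in\tau(s)=\tau(s')$, so $(s',v_2')\in R_q$ for some $v_2'$.
Continuing the first part of the path accordingly gives $ws'\sim v_1v_2'$.
Thus $v_1v_2'$ is in the class of $ws$, and $|v_2'|\leq|v_2|$ by the choice of $v$.
By~\eqref{eq:lip}, we have $|v_2|\leq n(|s|+1)$ and $|s'|\leq n(|v_2'|+1)$.
\end{proof}

\begin{lemma}\label{lem:short}
For every $(s,t)\in R_q$ there is $(s_0,t_0)\in R_q$ with $\tau(s_0)=\tau(s)$, $\tau(t_0)=\tau(t)$ and $|s_0|+|t_0|<n4^n$.
\end{lemma}

\begin{proof}
Take a shortest path from $q$ to a final state whose two label components have types $\tau(s)$ and $\tau(t)$.
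Colour each point of the path by its state and by the types of the two words that remain to be read.
If two points had the same colour, we could delete the part between them.
By~\eqref{eq:cong}, this would preserve the types of both label components.
So the path has at most $n4^n$ points.
\end{proof}

Put $B=n(n^24^n+1)$.
The \emph{lag} of a path with label $(u,v)$ is $\bigl||u|-|v|\bigr|$.

\begin{proposition}[Bounded lag]\label{prop:lag}
Let $\tau(s)=\tau(s')$, and consider an accepting path with label $(ws,ws')$.
Every initial part of this path whose label $(u_1,v_1)$ satisfies $\min(|u_1|,|v_1|)\leq|w|$ has lag at most $B$.
\end{proposition}

\begin{proof}
Let the initial part end in state $q$, and let $(u_2,v_2)\in R_q$ be the label of the rest of the path.
Lemma~\ref{lem:short} gives $(s_0,t_0)\in R_q$ with $\tau(s_0)=\tau(u_2)$, $\tau(t_0)=\tau(v_2)$ and $|s_0|,|t_0|<n4^n$.
Completing the initial part by this pair shows that
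\[
u_1s_0\sim v_1t_0.
\]

Suppose that $|u_1|\leq|v_1|$.
Then $u_1$ is a prefix of $w$, say $w=u_1w'$, and $v_1=u_1z$ for some $z$.
We have $u_2=w's$ and $zv_2=w's'$, so $\tau(u_2)=\tau(zv_2)$ by~\eqref{eq:cong}.
Using~\eqref{eq:cong} once more,
\[
\tau(s_0)=\tau(u_2)=\tau(zv_2)=\tau(zt_0).
\]
Since $u_1s_0\sim u_1zt_0$, Lemma~\ref{lem:exchange} yields $|z|\leq|zt_0|\leq B$.

If instead $|u_1|>|v_1|$, then $u_1=v_1z$, and the same computation gives $\tau(t_0)=\tau(zs_0)$.
As $\sim$ is symmetric, $v_1t_0\sim v_1zs_0$, and Lemma~\ref{lem:exchange} yields $|z|\leq B$ again.
\end{proof}

\subsection{Selection of the Representatives}\label{sec:select}

We order words lexicographically after annotating each position with the type of the remaining suffix.
Let $\key(\eps)=\bot$, and $\key(as)=(a,\tau(s))$ for a letter $a$ and a word $s$.
Fix a linear order $<$ on the finitely many types and keys.
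For $u=a_1\cdots a_k$, define the sequence
\[
\ann(u)=\tau(u),\ \key(a_1\cdots a_k),\ \ldots,\ \key(a_k),\ \key(\eps).
\]
This sequence determines $u$.
Its only entry $\bot$ is the last one, so it is never a proper prefix of another such sequence.
Write $v\prec u$ if $\ann(v)$ is lexicographically smaller than $\ann(u)$.
Then $\prec$ is a strict linear order, and $v\prec u$ holds iff
\begin{enumerate}
\item[(a)] $\tau(v)<\tau(u)$, or
\item[(b)] $u=ws$ and $v=ws'$ for some $w,s,s'$ with $\tau(s)=\tau(s')$ and $\key(s')<\key(s)$.
\end{enumerate}
To see this, note that by~\eqref{eq:cong}, $\ann(u)$ and $\ann(v)$ agree on their first $j+1$ entries iff $u=ws$ and $v=ws'$ with $|w|=j$ and $\tau(s)=\tau(s')$.
The next entries are then $\key(s)$ and $\key(s')$.

Let $C$ consist of the $\prec$-least word of each class.
The classes are finite, so $C$ is a cross-section.

\begin{proposition}\label{prop:regular}
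The set $C$ is effectively regular.
\end{proposition}

\begin{proof}
We have $C=D\setminus(N_a\cup N_b)$, where $N_a$ (resp., $N_b$) is the set of words $u$ for which some $v\sim u$ satisfies~(a) (resp.,~(b)).
The set $N_a$ is a projection of the intersection of $\sim$ with a finite union of products of regular languages, so it is regular.

To handle $N_b$, call \emph{configuration} a triple $c=(q,z,z')$ where $q\in Q$, the words $z,z'$ have length at most $B$, and at least one of them is empty.
For such a triple, define two languages.
\begin{itemize}
\item $W_c$ is the set of words $w$ such that some path from an initial state to $q$ has label $(wz,wz')$, and all its initial parts have lag at most $B$.
\item $S_c$ is the set of words $s$ for which there is $s'$ with $(s,s')\in(z,z')\cdot R_q$, $\tau(s)=\tau(s')$ and $\key(s')<\key(s)$.
\end{itemize}
The language $S_c$ is regular for the same reason as $N_a$.

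The language $W_c$ is accepted by the following automaton with silent moves.
Its states are the configurations, its initial states are the triples $(p,\eps,\eps)$ with $p$ initial in $\Au$, and its final state is $c$.
A transition of $\Au$ from $p$ to $p'$ that reads $a$ on the first tape gives rise to
\begin{itemize}
\item a silent move from $(p,y,\eps)$ to $(p',ya,\eps)$, if $|y|<B$;
\item a move reading $a$ from $(p,\eps,ay)$ to $(p',\eps,y)$.
\end{itemize}
Transitions on the second tape are treated symmetrically.
This automaton reads the common prefix of the two tapes and stores the letters by which one tape is ahead.

The following claim completes the proof.

\medskip\noindent\textbf{Claim.} $N_b=\bigcup_c W_c\,S_c$.\medskip

If $w\in W_c$ and $s\in S_c$ with witness $s'$, then joining the two paths gives $ws\sim ws'$.
Hence $ws\in N_b$.

Conversely, let $ws\sim ws'$ with $\tau(s)=\tau(s')$ and $\key(s')<\key(s)$.
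Cut an accepting path with label $(ws,ws')$ at the first point where it has read at least $|w|$ letters on both tapes.
Each transition reads a single letter, so the part before the cut has label $(wz,wz')$ with $z$ or $z'$ empty.
By Proposition~\ref{prop:lag}, all initial parts of it have lag at most $B$.
If $q$ is the state at the cut, then $c=(q,z,z')$ is a configuration, $w\in W_c$, and $s\in S_c$.
\end{proof}

The construction has a fixed number of stages, each of elementary cost.
This proves Theorem~\ref{thm:main}.

\begin{remark}\label{rem:promise}
It is undecidable whether a rational relation $R$ is an equivalence~\cite{Joh86}, but the construction does not have to take this on trust.
It terminates on every input and returns a rational relation $f\subseteq R$.
Using Proposition~\ref{prop:neq}, one can test whether $f$ is a total function with $f(u)=f(v)$ for all $(u,v)\in R$.
If the test fails, $R$ is not an equivalence on $\Sigma^*$.
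If it succeeds, the kernel of $f$ is exactly the equivalence generated by $R$.
\end{remark}

\subsection{Completeness of Relativized Stuttering}\label{sec:stutter}

Let $\Gamma$ be a finite set of fresh propositions.
A \emph{finite-state labelling} is a length-preserving rational function $\lambda:\Sigma^+\to(2^{\AP\cup\Gamma})^+$ that only adds propositions of $\Gamma$ to its input.
It plays the role of the labelling of positions by the truth values of LTL formulas in~\cite{BPS21}, with regular properties of the past and the future in place of LTL.

\begin{theorem}\label{thm:stutter}
For every observer $\sim$, one can construct a set $\Gamma$ and a finite-state labelling $\lambda$ such that for all non-empty histories $u$ and $v$,
\[
u\sim v\iff \eq_\Gamma\bigl(\widehat{\lambda(u)},\widehat{\lambda(v)}\bigr).
\]
\end{theorem}

\begin{proof}
Let $f$ be given by Theorem~\ref{thm:main}.
Like every rational function, it is computed on non-empty words by an unambiguous transducer whose transitions read one letter and write a word~\cite{Ber79}.
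Let the first transition of each run also write a fresh symbol $\$$ in front, and let $\ell$ bound the length of the word written by a transition.

Cut $\$f(u)$ into consecutive chunks $c_0,\ldots,c_m$ of length $\ell$, the last one being non-empty but possibly shorter.
A transition \emph{opens} a chunk if it writes its first letter.
Each transition opens at most one chunk, and the first transition opens $c_0$.

Let $\Gamma$ contain a proposition $(c,b)$ for each word $c$ of length at most $\ell$ and each $b\in\{0,1\}$.
The function $\lambda$ labels each position of $u$ by $(c_j,j\bmod2)$, where $c_j$ is the last chunk opened at or before that position.
A transducer computes $\lambda$ by guessing each chunk when it is opened and verifying the guess afterwards.
The $\Gamma$-view of $\widehat{\lambda(u)}$ is
\[
\{(c_0,0)\}\,\{(c_1,1)\}\cdots\{(c_m,m\bmod2)\}\,\emptyset .
\]
This view determines $f(u)$ and is determined by it.
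\end{proof}

It is undecidable whether a rational relation is synchronous~\cite{FR68}.
For observers the situation is different.

\begin{corollary}\label{cor:sync}
Given an observer $\sim$, one can decide whether it is synchronous, and whether some quantifier-free $\HLTL$ formula defines $\{(\widehat u,\widehat v)\mid u\sim v\}$.
\end{corollary}

\begin{proof}
The class of $\eps$ is regular, so it does not affect whether $\sim$ is synchronous.
The labelling $\lambda$ of Theorem~\ref{thm:stutter} is injective, and it is synchronous because it is rational and length-preserving~\cite{FS93}.
Hence $\sim$ is synchronous iff the relation $\{(\lambda(u),\lambda(v))\mid u\sim v\}$ is.
The latter is accepted by a \emph{deterministic} two-tape automaton with end markers, which checks both words for membership in $\lambda(\Sigma^+)$ while comparing their $\Gamma$-views.
For such automata, being synchronous is decidable~\cite{BG23}.

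If $\sim$ is not synchronous, it is not definable in $\HLTL$.
Otherwise, enumerate the synchronous equivalence relations until one equals $\sim$; Theorem~\ref{thm:policy} below provides the equality test.
This yields a B\"uchi automaton for the set of pairs $(\widehat u,\widehat v)$ with $u\sim v$.
It is decidable whether its language is definable in LTL~\cite{DG08}.
\end{proof}

\section{Model Checking with Arbitrary Observers}\label{sec:mc}

We now apply Theorem~\ref{thm:main} to verification.
Subsection~\ref{sec:policy} treats universal specifications over histories, Subsection~\ref{sec:omega} lifts them to infinite traces, and Subsection~\ref{sec:chain} adds quantifier alternation.

\subsection{Flow Policies}\label{sec:policy}

A \emph{flow policy} is a sentence
\[
\forall x_1.\cdots\forall x_k.\ P(x_1,\ldots,x_k)\rightarrow\beta,
\]
where $P$ is a rational relation, given by a $k$-tape automaton, and $\beta$ is built by $\wedge$ and $\vee$ from atoms $x_i\sim x_j$.
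Different atoms may use different observers.
A Kripke structure $\Ku$ satisfies the policy if the sentence is true when the variables range over $\Hist(\Ku)$.

\medskip\noindent\textbf{Examples of Specifications.}
Noninterference in the style of Goguen and Meseguer~\cite{GM82} is the policy $\forall x.\forall y.\,P(x,y)\rightarrow x\sim y$.
Here $P$ relates the histories with the same sequence of low inputs, and $\sim$ is the observer of the low user.
If $P$ says that $k$ histories have the same low inputs, the conclusion $\bigvee_{i<j}x_i\sim x_j$ states that the secrets can cause at most $k-1$ distinguishable behaviours.
In both examples, the premise and the conclusion may align the histories in unrelated ways.

\medskip
We first observe that the assumption on the atoms is needed.

\begin{proposition}\label{prop:undec}
Model checking flow policies is undecidable if $\beta$ may be a single atom that denotes a rational partial order, or a reflexive and symmetric rational relation.
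\end{proposition}

\begin{proof}
Let $0,1\in\Sigma$ be distinct, and let $\Hist(\Ku)=\Sigma^*$.
For a rational $T\subseteq\Sigma^*\times\Sigma^*$, put $T'=\{(0u,1v)\mid(u,v)\in T\}$.
Adding the identity to $T'$ gives a partial order, and adding also the inverse of $T'$ gives a reflexive and symmetric relation.
With the premise $0\Sigma^*\times1\Sigma^*$ and either relation as the conclusion, the policy holds iff $T=\Sigma^*\times\Sigma^*$.
This is undecidable~\cite{FR68}.
\end{proof}

\begin{theorem}\label{thm:policy}
Model checking flow policies is decidable in elementary time, and it is in \NL\ for a fixed policy.
In particular, it is decidable whether a rational relation is contained in an observer, and whether two observers are equal.
\end{theorem}

\begin{proof}
For each atom $\alpha=(x_i\sim x_j)$ of $\beta$, let $f_\alpha$ be the function of Theorem~\ref{thm:main} for $\sim$.
We build an automaton $\Bu$ with two tapes for each atom.
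It guesses a tuple $(u_1,\ldots,u_k)$ letter by letter, following a run of the automaton for $P$, and it runs a copy of $\Ku$ on each $u_i$.
For each atom $\alpha=(x_i\sim x_j)$, it also feeds the guessed letters of $u_i$ and of $u_j$ to two copies of the automaton for $f_\alpha$.
The second tapes of these two copies are the tapes of $\alpha$.
Thus $\Bu$ accepts the tuples $(f_\alpha(u_i),f_\alpha(u_j))_\alpha$ for which $(u_1,\ldots,u_k)\in P\cap\Hist(\Ku)^k$.

Call a set $A$ of atoms \emph{falsifying} if $\beta$ is false when exactly the atoms of $A$ are false.
As $\beta$ is monotone, the policy fails iff, for some falsifying $A$, the automaton $\Bu$ accepts a tuple in which the two words of each $\alpha\in A$ differ.
Proposition~\ref{prop:neq} decides this.
For a fixed policy, $\Bu$ is computable from $\Ku$ in logarithmic space.
The last assertion is the case $\Hist(\Ku)=\Sigma^*$.
\end{proof}

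\subsection{Infinite Traces}\label{sec:omega}

Read as a B\"uchi automaton, a $k$-tape automaton accepts a tuple of traces if the tuple labels an infinite path that starts in an initial state and visits final states infinitely often.
The accepted relations are called \emph{$\omega$-rational}.
They include the relations defined by quantifier-free $\HLTL$ formulas and by existential trajectory formulas~\cite{BPS22}.
They are effectively closed under intersection with products of $\omega$-regular languages.
From a non-empty one, we can compute a tuple of ultimately periodic traces, by finding an accepting lasso whose cycle reads every tape.

An \emph{$\omega$-observer} is an $\omega$-rational equivalence relation $\approx$ on $\Sigma^\omega$.
Theorem~\ref{thm:main} does not carry over: equality at all but finitely many positions has no $\omega$-regular cross-section~\cite{KL08}.
But no finite observation ever tells two traces apart under that relation.
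We consider the observers for which finite evidence suffices, possibly together with a finite amount of information about the future.

\begin{definition}[Finite refutability]
Let $\Fam$ be a finite family of $\omega$-regular languages.
An $\omega$-observer $\approx$ is \emph{$\Fam$-refutable} if, whenever $\pi\not\approx\pi'$, there are histories $u,u'$ and languages $L,L'\in\Fam$ such that $\pi\in uL$, $\pi'\in u'L'$, and no pair in $uL\times u'L'$ is related by $\approx$.
\end{definition}

Every topologically closed $\omega$-observer is $\{\Sigma^\omega\}$-refutable.
Equality of $\Gamma$-views is not closed, but it is $\Fam$-refutable when $\Fam$ consists of $\Sigma^\omega$ and, for each $\Gamma'\subseteq\Gamma$, the set of traces whose projection onto $\Gamma$ is constantly $\Gamma'$.

An \emph{$\omega$-flow policy} is a flow policy whose premise is $\omega$-rational and whose atoms use $\omega$-observers.
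Its variables range over $\Lang(\Ku,F)$.

\begin{theorem}\label{thm:omega}
Given a fair finite Kripke structure $(\Ku,F)$, a family $\Fam$, and an $\omega$-flow policy whose observers are $\Fam$-refutable, one can decide whether $\Lang(\Ku,F)$ satisfies the policy.
\end{theorem}

\begin{proof}
An $\omega$-regular language has finitely many left quotients, so we may assume that $\Fam$ is closed under them.
The prefixes $u,u'$ in the definition of refutability can then be replaced by any longer prefixes of $\pi,\pi'$.
The \emph{profile} of a trace is the set of languages of $\Fam$ that contain it.

Let $\Bu$ be a B\"uchi automaton for $P\cap\Lang(\Ku,F)^k$.
Consider a state $r$ and a $k$-tuple $\bar X$ of profiles such that $\Bu$ accepts, from $r$, some tuple of traces with profiles $\bar X$.
For each such pair $(r,\bar X)$, compute one such tuple $(\xi_1,\ldots,\xi_k)$ of ultimately periodic traces.
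A \emph{test} is a tuple $(u_1\xi_1,\ldots,u_k\xi_k)$, where $(\xi_1,\ldots,\xi_k)$ was computed for some $(r,\bar X)$ and $(u_1,\ldots,u_k)$ labels a path from an initial state to $r$.

\medskip\noindent\textbf{Claim.} The policy holds iff every test satisfies $\beta$.\medskip

Every test is accepted by $\Bu$, which gives one direction.
Conversely, let $\Bu$ accept a tuple that falsifies $\beta$, and choose refuting prefixes for each false atom.
Cut an accepting path at a point where all these prefixes have been read.
Let $r$ be the state at the cut, and let $\bar X$ be the profiles of the unread suffixes.
Replacing these suffixes by the tuple computed for $(r,\bar X)$ yields a test.
The profiles are unchanged, so each false atom remains false.
By monotonicity, the test falsifies $\beta$, and the claim follows.

Let $\Xi$ be the finite set of all computed traces.
We regard them as new letters, so that a finite word $u\xi\in\Sigma^*\Xi$ denotes a trace.
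The tests then form a rational relation on finite words.
For each $\omega$-observer $\approx$ of the policy, let $u\xi\sim v\eta$ iff the denoted traces are related by $\approx$.
This is an equivalence on $\Sigma^*\Xi$.

It is also rational.
An automaton for it simulates the one for $\approx$.
After reading the letter $\xi$ on a tape, it supplies the further letters of that tape from a lasso for $\xi$, kept in its finite control.
Once both tapes are exhausted, it accepts iff the automaton for $\approx$ accepts the two remaining ultimately periodic suffixes from the current state.
There are finitely many such conditions, and each is decidable.

So $\sim$ is an observer, and Theorem~\ref{thm:policy} decides whether all tests satisfy $\beta$.
\end{proof}

\subsection{Quantifier Alternation}\label{sec:chain}

We return to histories.
A \emph{hierarchical sentence} is a first-order sentence with atoms $x\in L$, for regular languages $L$, and $x\sim_jy$, for observers
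\[
{\sim_1}\supseteq{\sim_2}\supseteq\cdots\supseteq{\sim_h}.
\]
Its variables range over $\Hist(\Ku)$.
The observers may stand for increasing security clearances, and the last one may be equality.
Theorem~\ref{thm:policy} decides whether given observers form such a chain.
Some condition of this kind is necessary: the reduction from Post's Correspondence Problem in~\cite{BPS21} needs only two existential quantifiers and two observers.

\begin{theorem}\label{thm:chain}
Model checking hierarchical sentences is decidable.
\end{theorem}

\begin{proof}
Since $\Hist(\Ku)$ is regular, we may let the variables range over $\Sigma^*$.
We eliminate quantifiers one at a time.
Let $\sim_0$ relate all words, and let $\depth(u,v)$ be the greatest $j$ with $u\sim_jv$.
For a regular language $L$, the set $[L]_j$ of words that are $\sim_j$-related to a word of $L$ is regular.

By Boolean manipulations, it suffices to consider
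\[
\exists y.\ y\in L\wedge\bigwedge_{i=1}^m\depth(y,x_i)=d_i.
\]
If $m=0$, this is an emptiness test.
Otherwise, assume that $d=d_1$ is the greatest $d_i$, and put $J=\{i\mid d_i=d\}$.
If $y\sim_dx_1$, then $y$ and $x_1$ are $\sim_j$-related to the same words for all $j\leq d$.
So the formula is equivalent to the conjunction of
\begin{itemize}
\item $\depth(x_1,x_i)=d_i$ for $i\notin J$, and $x_1\sim_dx_i$ for $i\in J$;
\item[$(*)$] some $y\in L$ satisfies $y\sim_dx_1$ and, if $d<h$, also $y\not\sim_{d+1}x_i$ for all $i\in J$.
\end{itemize}
If $d=h$, then $(*)$ says that $x_1\in[L]_h$.

Let $d<h$, and let $t$ be the number of $\sim_{d+1}$-classes that meet both $L$ and $\{x_i\mid i\in J\}$.
Each of the possible values $0,\ldots,m$ of $t$ is described by a Boolean combination of the atoms $x_i\in[L]_{d+1}$ and $x_i\sim_{d+1}x_{i'}$.
Given the first item, $(*)$ says that the $\sim_d$-class of $x_1$ includes at least $t+1$ classes of $\sim_{d+1}$ that meet $L$.

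This is a regular property of $x_1$, by Theorem~\ref{thm:main}.
Let $L_1$ be a regular cross-section of the restriction of $\sim_{d+1}$ to $L$.
Obtain $L_{j+1}$ from $L_j$ by removing a regular cross-section of the restriction of $\sim_d$ to $L_j$.
Each step removes exactly one word from every $\sim_d$-class that still has one.
Hence $(*)$ is equivalent to $x_1\in[L_{t+1}]_d$.
\end{proof}

\section{Conclusions}

We have shown that every finite-state notion of indistinguishability on finite executions has a finite-state canonical form, however its automaton aligns them.
This answers Johnson's question, and it shows that the relativized stuttering of~\cite{BPS21}, extended to regular labellings, captures all such notions.
It also gives decidable model checking under a semantic condition, in place of a restriction on the alignment.

Several questions remain.
Our construction is elementary but costs several exponentials, and we have not determined the exact complexity of model checking flow policies.
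On infinite traces, we do not know whether Theorem~\ref{thm:omega} holds for all $\omega$-observers, nor whether every finitely refutable $\omega$-observer has an $\omega$-regular cross-section.
Finally, it would be useful to characterize the observers for which the labelling of Theorem~\ref{thm:stutter} can be defined in LTL.

\end{document}
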